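\documentclass[a4paper,11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{lemmadefi}[thm]{Lemma - Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sys}{\operatorname{sys}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\Mod}{\operatorname{Mod}_g}
\newcommand{\Tg}{\mathcal T_g}
\newcommand{\Tgh}{\widehat{\mathcal T}_g}
\newcommand{\Mg}{\mathcal M_g}
\newcommand{\Mgb}{\overline{\mathcal M}_g}
\newcommand{\HH}{\mathbb H^2}

\begin{document}

\title[Large systole and switching of triangulations]{Hyperbolic surfaces of large systole and switching of triangulations}
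\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two points of the Teichm\"uller space of genus $g$ having systole at least $L$ are joined by a path along which the systole is at least $cL$, where $c>0$ depends neither on $g$ nor on $L$. The proof rests on a ``switching'' theorem, which transforms triangulations without short cycles into one another by elementary moves creating no short cycle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a question on hyperbolic surfaces, together with a problem on triangulations to which it can be reduced. The question is how much the systole has to drop when one surface of large systole is deformed into another. Triangulations are treated first, in Section~\ref{combsec}, and surfaces in Section~\ref{modsec}.

We begin with the background. The systole, $\sys X$, of a closed hyperbolic surface $X$ is the length of its shortest closed geodesic. It defines a topological Morse function on the Teichm\"uller space $\Tg$, by H.~Akrout \cite{Ak}, and descends to the moduli space $\Mg$. Its maximum has order $\log g$, by P.~Buser and P.~Sarnak \cite{BS}; recently Y.~Cai \cite{Cai} obtained the lower bound $(1-o(1))\log g$ in all large genera.

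If $L$ is below the constant of the collar lemma, the set $\{\sys\geq L\}$ is a deformation retract of $\Tg$, by L.~Ji and S.~Wolpert \cite{JW}; in particular it is connected. This fails at higher levels. M.~Fortier Bourque and K.~Rafi \cite{FR} found local maxima at arbitrarily large heights, whose number at a given height grows faster than exponentially along a sequence of genera. They also record M.~Mirzakhani's question of whether moduli space has ``long fingers'', that is, how far one may have to descend from a local maximum before meeting another critical point. We consider the global form of this problem: how far must one descend in order to reach \emph{every} other surface of systole at least $L$? As far as we know, the only level known to suffice was the constant of the collar lemma, however large $L$ is.

Our main result, Theorem~\ref{main}, determines this level up to a universal factor. There is a constant $c>0$ such that, for all $g\geq 2$, any two points $X_0,X_1\in\Tg$ are joined by a path $X_t$ with
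\begin{equation}\label{maineq}
\sys X_t\ \geq\ c\,\min\{\sys X_0,\ \sys X_1\}\qquad\text{for all }t\in[0,1].
\end{equation}
The same then holds in $\Mg$. Thus surfaces of logarithmic systole are connected to one another through surfaces of logarithmic systole, and every mapping class is the monodromy of a loop of such surfaces (Corollary~\ref{cor}). By the examples of \cite{FR} one cannot take $c=1$. The estimate is multiplicative; we do not decide whether the additive length of fingers, as defined in \cite{FR}, is bounded.

We now describe the combinatorial part. We glue large hyperbolic triangles along their sides, and call girth the length of the shortest essential curve in the complement of the unit discs around the vertices. A switch cuts two edges and glues the four resulting sides in a different way. Theorem~\ref{switch} states that gluings of large girth with few vertices can be transformed into one another by switches, contractions of edges and changes of lengths, while the girth stays large. We reduce it to equilateral gluings in Subsection~\ref{redsec}, and treat these in Subsection~\ref{proofsec}.

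Raising the girth by switching distant edges is an idea of P.~Erd\H os and H.~Sachs \cite{ES}, applied to hyperbolic surfaces by B.~Petri and A.~Walker \cite{PW}. Exchanging the ends of two edges by means of one-edge contractions, while conserving a global property of the graph, is a technique used by L.~Caporaso \cite{Cap}, for whom the property is 3-edge-connectivity.

To realize a switch by a path of surfaces we allow some curves to be pinched. For this reason, in Section~\ref{modsec} we replace the systole by the Margulis number, which ignores isolated short curves and makes sense for stable curves. A large Margulis number is a version of the tangle-free condition of L.~Monk and J.~Thomas \cite{MT}. Proposition~\ref{repair} converts a path with large Margulis number into a path with large systole. Our moves also change the genus, and we make up for the missing genus with nodes placed far from one another. This gives the result in $\Mg$. The passage to $\Tg$ uses chord slides, through a theorem of A.~J.~Bene \cite{Be}.

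\section{The switching theorem}\label{combsec}

\subsection{Terminology}
Throughout the paper $R$ is a real number larger than a suitable absolute constant. The constants implicit in $O(\cdot)$ are absolute. Surfaces and triangles are oriented.

\begin{defi}
A hyperbolic triangle with side lengths $l_1,l_2,l_3$ is \emph{admissible} if
$$
l_i\leq 2R\quad\text{and}\quad l_j+l_k-l_i\geq R/2\qquad\text{whenever }\{i,j,k\}=\{1,2,3\}.
$$
\end{defi}

These conditions are convex in the lengths. They imply that the sides have length at least $R/2$, and that each vertex has distance at least $R/4$ from the opposite side. In any hyperbolic triangle of perimeter $2s$, the angle $\alpha$ opposite to the first side satisfies
\begin{equation}\label{angle}
\sin^2\frac\alpha2=\frac{\sinh(s-l_2)\sinh(s-l_3)}{\sinh l_2\,\sinh l_3},
\qquad\text{hence}\qquad \alpha\leq\pi e^{-(l_2+l_3-l_1)/2}.
\end{equation}
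So the angles of an admissible triangle lie between $e^{-2R}$ and $\pi e^{-R/4}$, and its area is at least $1$. By removing the open sectors of radius $1$ at the vertices we get the \emph{truncated triangle}, whose intrinsic diameter is at most $3R$.

\begin{nota}{\it Gluings.}
A \emph{partial gluing} $P$ is a finite set of admissible triangles, together with a set of disjoint pairs of sides, paired sides having equal length. A pair $\{a,b\}$ is called an \emph{edge} and written $ab$; an unpaired side is \emph{free}. To \emph{cut} an edge is to make its two sides free.

Identifying paired sides by orientation reversing isometries we obtain a hyperbolic cone surface $Z(P)$, possibly with boundary. We denote by $S(P)\subset Z(P)$ the union of the truncated triangles. It retracts onto the dual graph of $P$. The \emph{distance} between two edges is always measured by paths in $S(P)$, and two edges are \emph{far} if their distance is at least $100R$.

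A \emph{gluing} is a connected partial gluing $T$ without free sides. If $T$ has $N$ triangles and $V$ vertices, then the genus of $Z(T)$, also called the genus of $T$, is
\begin{equation}\label{euler}
1+N/4-V/2.
\end{equation}
\end{nota}

\begin{nota}{\it Cycles and passages.}
A curve in $S(P)$ determines a walk in the dual graph. If it enters and leaves a triangle through the same side, we can replace that portion by a segment of the side without increasing the length. So it is enough to consider reduced walks, i.e. those for which this never happens.

A \emph{cycle} is a nonempty, cyclically reduced closed walk. Cycles correspond to the nontrivial free homotopy classes of $S(P)$. A \emph{passage} is a nonempty reduced walk which begins and ends at free sides. An arc with ends on free sides either reduces to a passage, or is homotopic into one free side. The \emph{length} of a cycle or passage is the least length of a curve following it. It depends only on the sequence of triangles and sides that are crossed, and only finitely many cycles and passages have length below a given bound.

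The \emph{girth} of $P$ is the least length of a cycle. It is continuous in the lengths of the sides.
\end{nota}

\begin{remark}\label{close}
Let $P$ be obtained by cutting some edges of a gluing $T$. A passage of $P$ with both ends on sides of the same edge of $T$ has length at least $\girth T-2R$. Indeed, it can be closed up along that edge to an essential curve of $S(T)$.
\end{remark}

\begin{lemma}\label{M}
There is an absolute constant $C\geq1$ such that, for $M:=\lceil e^{CR}\rceil$ and every gluing $T$, the following hold.
\begin{enumerate}
\item Given an edge, at most $M$ edges are not far from it.
\item If the length of each edge is changed by at most $R/M$, and the triangles remain admissible, then the new girth is at least half of the old one.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a maximal $1/4$-separated subset of $S(T)$, for the distance of $Z(T)$. The open unit ball around a point of $S(T)$ contains no vertex, so it is the image of a hyperbolic unit disc by a local isometry. Hence each chosen point has boundedly many others within distance $3/4$. A path of length $O(R)$ in $S(T)$ is followed by a chain of $O(R)$ chosen points, with steps at most $3/4$. Therefore the $100R$-neighbourhood of an edge in $S(T)$ is covered by $e^{O(R)}$ balls of radius $1/4$ centred in $S(T)$.

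An admissible triangle is convex, of area at least $1$ and diameter at most $2R$. So its portion within distance $1/2$ of any of its points has area at least $e^{-O(R)}$. Comparing with the area of a unit ball, each of our balls meets $e^{O(R)}$ triangles.

(2) Place a triangle in the hyperboloid model, with one vertex at the origin. The matrix of its vertices and the inverse matrix have entries $e^{O(R)}$, by the bounds on sides and angles. Changing the lengths by at most $\varepsilon$ changes the Gram matrix of the vertices by $e^{O(R)}\varepsilon$. So, for $\varepsilon=R/M$ and $C$ large, the linear map taking old vertices to new ones induces a $1.01$-bi-Lipschitz map of the triangles. Its restriction to a side depends only on the old and new lengths of that side, hence these maps define a homeomorphism of cone surfaces. Given an essential curve of the new truncated surface, pull it back and push it radially out of the unit discs around the vertices. The result is essential in $S(T)$ and at most twice as long.
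\end{proof}

For the rest of this section we fix an integer $g\geq M^4$.

\begin{defi}
Let $T$ be a gluing with $N$ triangles.
\begin{enumerate}
\item $T$ is \emph{good} if $\girth T\geq10R$, its genus is at most $g$, and $4g-4\leq N\leq5g$.
\item $T$ is \emph{standard} if it is good, $N=4g-2$, and all sides have length $R$.
\item $T$ is \emph{sparse} if it has genus $g$, at most $g/M$ vertices and girth at least $100R$, and if in every triangle $R\leq l_i\leq 2R$ and $l_j+l_k-l_i\geq3R/4$.
\end{enumerate}
\end{defi}

By \eqref{euler} a sparse gluing is good, and the condition on the genus in (1) is automatic if $N=4g-2$.

\subsection{Switches and collapses}

\begin{nota}{\it Switches.}
Let $T$ be a good gluing with $4g-2$ triangles. Let $ab$ and $cd$ be edges of equal length, at distance at least $10R$. A \emph{switch} replaces them by $ac,bd$ or by $ad,bc$.
\end{nota}

\begin{lemma}\label{ES}
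In this situation let $D\geq 10R$ be the distance between the two edges.
\begin{enumerate}
\item After either switch, every cycle crossing a new edge has length at least $\min\{D,\ 2\girth T-4R\}$.
\item At least one of the two switches gives a connected result, hence a good gluing.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be obtained by cutting the two edges. A cycle crossing a new edge is a concatenation of passages of $P$. If one of them joins $\{a,b\}$ to $\{c,d\}$, its length is at least $D$. If not, there are at least two of them, and Remark~\ref{close} applies to each. This proves (1).

Every component of $P$ contains one of the four sides. If the first switch gives a disconnected result, no component meets both $\{a,c\}$ and $\{b,d\}$. If the second does too, none meets both $\{a,d\}$ and $\{b,c\}$. Then the four sides lie in four different components, and $T$ is disconnected, a contradiction.
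\end{proof}

\begin{nota}{\it Collapses.}\label{collapse}
Let $T$ be good and let $e$ be an edge. By the bound on the girth, $e$ lies in two distinct triangles, and no two of their other four sides are paired. Suppose that these four sides have equal length, so that $e$ is a diagonal of a rhombus. Remove the rhombus. We get a partial gluing with four free sides, all of whose passages have length at least $\girth T-6R$, since they can be closed up through the rhombus. The \emph{collapse} of $e$ is obtained by pairing the free sides which were attached to the same removed triangle.

In the dual graph we have deleted $e$ and suppressed two vertices of valency two. Hence the result is connected if $e$ is not a bridge of the dual graph. Its girth is at least $\girth T-6R$. The number of vertices changes by one, so by \eqref{euler} the genus does not increase.
\end{nota}

\begin{defi}
Two good gluings are \emph{linked} if they are joined by a finite sequence of good gluings in which consecutive terms are related, in either order, by a switch, by a collapse, or by a continuous change of the lengths through good gluings.
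\end{defi}

\begin{lemma}\label{improve}
Let $T$ be a good gluing with $4g-2$ triangles. Suppose that its edges are coloured, that edges of the same colour have the same length, and that every colour occurs more than $M$ times. Then $T$ is linked, by switches of edges of equal colour, to a gluing of girth at least $20R$.
\end{lemma}

\begin{proof}
Suppose $\girth T<20R$. Take an edge crossed by a shortest cycle. By Lemma~\ref{M} some edge of the same colour is far from it. Switch the two so that the result is connected. Our cycle disappears, and by Lemma~\ref{ES} all new cycles are strictly longer. So either the girth increases, or it is unchanged and there are fewer shortest cycles. As our triangles have finitely many gluings, the process ends.
\end{proof}

\subsection{Reduction to equilateral gluings}\label{redsec}

\begin{prop}\label{reduce}
Every sparse gluing is linked to a standard gluing.
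\end{prop}

\begin{proof}
Let $V$ be the number of vertices, so that there are $4g-4+2V$ triangles. First move each length linearly to a nearest element of
$$
\mathcal L:=\{R+jR/(2M):\ j=0,\ldots,2M\}.
$$
The triangles remain admissible and, by Lemma~\ref{M}, the girth remains at least $50R$. Call $T$ the result.

Fix a spanning tree of the dual graph of $T$. There are $2g-1+V\geq 2g$ edges outside it, among which we can choose $2g/M$ or more that are pairwise far. Since $V\leq g/M$ and $g\geq M^4$, we may keep exactly
$$
(V-1)+(2M+1)(M+1)
$$
of them; we call them \emph{central}. A central edge lies in two triangles, which are adjacent to four more, which in turn are adjacent to eight more. These fourteen triangles form the \emph{patch} of the edge. As $\girth T\geq 50R$, the dual graph of a patch is a tree. A truncated patch has diameter at most $18R$.

Remove all the patches. A passage of the remaining partial gluing either joins two different patches, or can be closed up inside one patch to an essential curve of $S(T)$. In both cases its length is at least $32R$. Every cycle meeting a patch contains such a passage. Therefore the girth stays at least $32R$ if we change the lengths of the interior edges of the patches in any admissible way, or collapse central edges.

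In each patch make the following change, linearly in time. The central edge receives a prescribed length in $\mathcal L$. The four edges next to it receive length $2R$. For each of the eight following edges, its length $l$ becomes $\max\{l,3R/2\}$. The six inner triangles are then clearly admissible. So are the eight outer ones, because their unchanged sides have length at least $R$. By convexity all the intermediate triangles are admissible.

We prescribe each element of $\mathcal L$ on $M+1$ central edges. The other $V-1$ central edges receive length $R$, and we then collapse them one at a time. They lie outside a spanning tree, so connectedness is preserved. We reach a good gluing with $4g-2$ triangles, whose lengths lie in $\mathcal L$, each occurring more than $M$ times.

Colour each side by its present length $l$, and at time $t\in[0,1]$ give it the length $(1-t)l+tR$. There are finitely many gluings respecting the colours, and the girth of each is uniformly continuous in $t$. So there is $\eta>0$ such that each of these girths varies by less than $10R$ on any interval of length $\eta$. We now alternate two operations: we raise the girth to at least $20R$ by Lemma~\ref{improve}, and we increase $t$ by at most $\eta$. After finitely many steps $t=1$ and the gluing is standard.
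\end{proof}

\subsection{Proof of the switching theorem}\label{proofsec}

\begin{thm}\label{switch}
Any two gluings, each of which is sparse or standard, are linked.
\end{thm}

\begin{proof}
By Proposition~\ref{reduce} it suffices to link two standard gluings $T$ and $T^*$. We regard them as gluings of the same set of triangles. By Lemma~\ref{improve} we may assume $\girth T^*\geq20R$.

Choose $10M$ pairwise far edges of $T^*$ outside a spanning tree of its dual graph, and cut them. We get a connected partial gluing $H$. An edge of $T$ is called \emph{fixed} if it is an edge of $H$, and \emph{loose} otherwise. We shall switch only loose edges, until $T$ contains $H$. The current gluing is always denoted by $T$.

\begin{claim}\label{supply}
Given at most three edges of $T$, there is a loose edge $f$ which is far from them, and which is not a bridge of the dual graph with those edges deleted.
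\end{claim}

Let $\beta$ be the first Betti number of the dual graphs of $T$ and $T^*$. After the deletion the first Betti number is at least $\beta-3$, whereas the fixed edges form a graph whose first Betti number is at most $\beta-10M$. Hence at least $10M-3$ of the remaining loose edges are not bridges. At most $3M$ of them fail to be far from the given edges. The claim is proved.

If $e$ is a loose edge among the given ones, we say that a switch of $e$ with $f$ \emph{scrambles} $e$. The result is connected: deleting $f$ does not change the components of the dual graph without $e$, and the new edges attach both sides of $e$ to the component of $f$. By Lemma~\ref{ES}, scrambling preserves the condition $\girth T\geq20R$.

A cycle shorter than $20R$ must cross a loose edge, since otherwise it would be a cycle of $T^*$. Scrambling a loose edge of a shortest cycle, and repeating as in the proof of Lemma~\ref{improve}, we arrange that $\girth T\geq20R$.

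Suppose that some edge $ab$ of $H$ is not an edge of $T$. Denote by $a'$ and $b'$ the sides currently paired with $a$ and $b$, and by $P$ the result of cutting the loose edges $aa'$ and $bb'$. We wish to replace them by $ab$ and $a'b'$. For this we need their distance to be at least $10R$, and the result to be connected. In the scrambles below, the given edges always include $aa'$ and $bb'$.

Call \emph{shortcut} a passage of $P$ from $\{a,a'\}$ to $\{b,b'\}$ of length less than $10R$.

\begin{claim}\label{shortcut}
Scrambling an edge $e$ creates no shortcut. It destroys the shortcuts which cross $e$, those which begin at $a'$ if $e=aa'$, and those which end at $b'$ if $e=bb'$.
\end{claim}

Cut $T$ along $aa'$, $bb'$, $e$ and $f$. A passage with an end on a side of $f$ has length at least $18R$, by Remark~\ref{close} and the choice of $f$. So a shortcut of the new gluing neither crosses a new edge, nor has an end on a side of $f$. It is therefore an old shortcut which does not cross $e$. If $e=aa'$, the new partner of $a$ is a side of $f$, so the shortcut begins at $a$. The case $e=bb'$ is symmetric, and the claim follows.

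A shortcut from $a$ to $b$ crossing only fixed edges would give a cycle of $T^*$ shorter than $12R$. Thus every shortcut can be destroyed by a scramble, and after finitely many scrambles none is left. The distance between $aa'$ and $bb'$ is now at least $10R$.

The desired switch gives a connected result if some component of $P$ meets both $\{a,b\}$ and $\{a',b'\}$. Suppose that none does. Let $P_1$ be the union of the components containing $a$ or $b$, and let $P_2$ be the union of those containing $a'$ or $b'$. Then $P_1$ has a loose edge $e$, for otherwise its triangles would form a union of components of $T^*$. Apply Claim~\ref{supply} to $aa',bb',e$.

\noindent Case 1: $f$ lies in $P_2$. Switch $e$ with $f$. This joins the component of $e$ to the component of $f$.

\noindent Case 2: $f$ lies in $P_1$. Switch $aa'$ with $f$. The new partner of $a$ is a side of $f$ and, as $f$ was not a bridge, it lies in the same component as $a$ or $b$.

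In both cases some component of the new $P$ meets both pairs, and by Claim~\ref{shortcut} there is still no shortcut. We may now switch to $ab,a'b'$. We get a good gluing with more fixed edges. Repeating the whole procedure, we reach a good gluing containing $H$.

Finally, all passages of $H$ have length at least $18R$, by Remark~\ref{close} and the choice of the edges that were cut. So every pairing of the free sides of $H$ gives a good gluing, in which distinct loose edges have distance at least $18R$. Any two pairings of a finite set are related by exchanges involving two pairs at a time, and here all such exchanges are switches. Hence we can reach $T^*$.
\end{proof}

The next statement will be used to pass from $\Mg$ to $\Tg$.

\begin{prop}\label{onevertex}
If a standard gluing exists, there is one with a single vertex and girth at least $20R$.
\end{prop}

\begin{proof}
By Lemma~\ref{improve} there are standard gluings of girth at least $20R$. Take one whose number $V$ of vertices is least. By \eqref{euler} $V$ is odd; suppose $V\geq3$.

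Let $\sigma$ be the involution pairing the sides, and let $\varphi$ rotate the sides of each triangle. The vertices are the orbits of $\varphi\sigma$, the two sides of an edge representing its two ends. The switch from $ab,cd$ to $ac,bd$ multiplies $\varphi\sigma$ by the transpositions $(a\,d)$ and $(b\,c)$. Each of these merges two orbits or splits one. The two possible switches correspond to the two ways of matching the ends of one edge with the ends of the other. If $a,d$ (or $b,c$) end up in the same orbit, the result is connected. A switch of far edges keeps the girth at least $20R$.

Choose edges $e_1$ and $e_2$ joining $x$ to $y$ and $y$ to $z$, where $x,y,z$ are distinct vertices. Suppose that some edge $f$, far from both, has an endpoint $w\neq y$. By symmetry we may assume $w\neq x$. Match the other end of $f$ with an end of $e_1$ lying at a different vertex, and match the end at $w$ with the remaining end of $e_1$. Both transpositions merge orbits, so $V$ drops by two. This contradicts minimality.

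Hence every edge far from $e_1$ and $e_2$ is a loop at $y$, and these loops account for all but at most $4M$ of the $12g-6$ ends of edges. In particular at most one vertex has valency greater than $4M$, and this holds for every minimizing gluing. Choose such a loop $f$, and an end of it which, together with the end of $e_1$ at $y$, divides the orbit $y$ into two parts with more than $4M$ elements each. Switch $e_1$ with $f$, matching these two ends. One transposition splits $y$, and the other merges $x$ with one of the parts. We get a minimizing gluing with two vertices of valency greater than $4M$, a contradiction.
\end{proof}

\section{Moduli of surfaces of large systole}\label{modsec}

\subsection{The Margulis number}
We identify a Riemann surface of negative Euler characteristic with its complete hyperbolic metric. We denote by $\Mod$ the mapping class group, by $\Tgh$ the augmented Teichm\"uller space, and by $\Mgb=\Tgh/\Mod$ the space of stable curves. A stable curve carries the hyperbolic metric of the complement of its nodes. We need two standard facts; see \cite{Ah} for the first, and \cite{Ab}, \cite{HK} for the second.

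\begin{fact}\label{ahlfors}
Consider a conformal metric on a closed Riemann surface which, near each point, is hyperbolic, or is a hyperbolic cone of angle at least $2\pi$, or is the maximum of two hyperbolic conformal metrics. Then it is pointwise at most the hyperbolic metric of the surface.
\end{fact}

\begin{fact}\label{aug}
\begin{enumerate}
\item $\Tg$ is dense in $\Tgh$, and every point of $\Tgh$ has a basis of neighbourhoods meeting $\Tg$ in connected sets.
\item If $Z_t\to Z$ in $\Tgh$, the complement in $Z$ of any small cusp neighbourhoods of the nodes embeds in $Z_t$ with bi-Lipschitz constant tending to $1$. The rest of $Z_t$ consists of neighbourhoods of nodes and collars of short geodesics.
\item Let $Z$ be a stable pointed curve, and let $F\subset Z$ be a finite set containing the nodes and no marked point. Suppose that, for arbitrarily small standard neighbourhoods $W$ of $F$, the surface $Z\smallsetminus W$ embeds in smooth pointed curves $Z_t$, respecting the marked points and with dilatation tending to $1$. Suppose that the complement of the image consists of an annulus for each node and a disc for each other point of $F$. Then $Z_t\to Z$ as stable pointed curves. If the embeddings respect markings, convergence holds in augmented Teichm\"uller space.
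\end{enumerate}
\end{fact}

\begin{defi}
The \emph{Margulis number} $\mu(Z)$ of a hyperbolic surface, or of a cone surface, is the supremum of the numbers $r$ such that, for every $z\in Z$, the loops at $z$ of length less than $r$ generate a cyclic subgroup of $\pi_1(Z,z)$. For a stable curve we take the minimum over the components of the complement of the nodes.
\end{defi}

Clearly $\mu\geq\sys$ on $\Tg$. By the Margulis lemma there is an absolute constant $\mu_0>0$ such that $\mu>\mu_0$ on $\Tg$.

\begin{remark}\label{open}
The set $\{\mu>r\}$ is open in $\Tgh$. Indeed, let $Z_n\to Z$ and $\mu(Z_n)\leq r$. Then $Z_n$ has two non-commuting loops of length at most $r+o(1)$ at some point. They cannot both lie in one collar or cusp, so they stay within bounded distance of the thick part. By Fact~\ref{aug}(2) they can be transferred to $Z$, and $\mu(Z)\leq r$.
\end{remark}

The proof of the next statement uses the wide collars of short geodesics on tangle-free surfaces; compare \cite{MT}.

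\begin{prop}\label{repair}
For every $r>0$ there is a continuous map
$$
\Phi:\{X\in\Tg:\ \mu(X)>r\}\longrightarrow\{X\in\Tg:\ \sys X\geq r/4\}
$$
such that $\Phi(X)=X$ whenever $\sys X\geq r/4$.
\end{prop}

\begin{proof}
Set $s=r/4$, and call a primitive closed geodesic $\gamma$ \emph{short} if its length $\ell$ is less than $s$. Define $w=w_\gamma>0$ by $\ell\cosh w=s$. A point of $\HH$ within distance $w$ of an axis of $\gamma$ is moved at most $s$ by the corresponding translation. So a point within distance $w+s$ is moved at most $3s<r$. As $\mu(X)>r$, these $(w+s)$-neighbourhoods of distinct axes are disjoint. Hence the short geodesics are simple, and have disjoint embedded collars of half-width $w_\gamma+s$.

For each short $\gamma$ remove the inner collar of half-width $w_\gamma$, and glue the two boundary circles by matching points on the same perpendicular to $\gamma$. Near the resulting seam the metric is
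$$
dt^2+\ell^2\cosh^2(|t|+w)\,d\theta^2,\qquad |t|\leq s,\quad\theta\in\mathbb R/\mathbb Z.
$$
In a conformal coordinate it is, along the seam, the maximum of two hyperbolic metrics. Let $\Phi(X)$ be the underlying Riemann surface. We mark it by the map from $X$ which is the identity outside the collars, and which compresses each collar linearly in its flat cylindrical coordinate. The collars and compression factors vary continuously with $X$, and the factor tends to $1$ as $\ell\to s$. So $\Phi$ is continuous, and it fixes surfaces without short geodesics.

By Fact~\ref{ahlfors} it remains to show that an essential closed curve has length at least $s$ in the glued metric. If it meets a seam, then either it leaves the annulus $|t|\leq s$ or it winds around it, and the bound is clear. Otherwise it is an essential curve of $X$ lying outside the inner collars. If it is homotopic to a multiple of a short geodesic, orthogonal projection to the axis shows that its length is at least $\ell\cosh w=s$. If not, its geodesic representative in $X$ has length at least $s$.
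\end{proof}

\subsection{The stable curves associated to a gluing}
In this subsection $R$, $M$ and $g\geq M^4$ are as in Section~\ref{combsec}. We set
$$
\rho:=R/1000,\qquad U:=\{\mu>\rho\}\subset\Mgb.
$$
Let $Z$ be a closed hyperbolic surface of genus $g-k$, and let $p=(p_1,\ldots,p_{2k})$ be distinct points of $Z$. We denote by $Z_p\in\Mgb$ the curve obtained by identifying $p_{2i-1}$ with $p_{2i}$ for each $i$. This construction extends continuously to stable pointed curves.

\begin{lemma}\label{puncture}
If $\mu(Z)\geq2\rho$ and the open balls $B(p_i,2\rho)$ are embedded and disjoint, then $Z_p\in U$.
\end{lemma}

\begin{proof}
Consider the loops at a point $z$ which are shorter than $2\rho$ in the hyperbolic metric of $Z\smallsetminus p$. We show that they generate a cyclic group. By the Schwarz lemma they are shorter than $2\rho$ in $Z$, so they lie in $B(z,\rho)$. If this ball contains some $p_i$, they lie in the punctured disc $B(p_i,2\rho)\smallsetminus p_i$, and we are done.

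Otherwise we can shorten them, inside $B(z,\rho)$, to geodesic loops of $Z$. We may assume that one of these is nontrivial, so that they generate an infinite cyclic subgroup $\langle\gamma\rangle$ of $\pi_1(Z,z)$. Let $E\subset\HH$ be the set of points at least as close to the axis of $\gamma$ as the base lift of $z$. It is convex, so all our loops lift to $E/\langle\gamma\rangle$. Each point of $E$ is moved less than $2\rho$ by a nontrivial power of $\gamma$, so $E$ contains no lift of any $p_i$. Thus our loops lie in the image of the cyclic group $\pi_1(E/\langle\gamma\rangle)$ in $\pi_1(Z\smallsetminus p,z)$.
\end{proof}

We say that $Z$ is \emph{roomy} if $\sys Z\geq10\rho$ and $0\leq k\leq ge^{-100\rho}$. We say that $p$ is \emph{wide} if its points have mutual distances at least $10\rho$.

\begin{lemmadefi}\label{class}
Let $Z$ be roomy. Then wide configurations $p$ exist, and the corresponding curves $Z_p$ all lie in one component of $U$, denoted by $[Z]$. This component is constant along any path of roomy surfaces.
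\end{lemmadefi}

\begin{proof}
The area of $6k$ balls of radius $20\rho$ is at most $6k\pi e^{20\rho}$, which is less than the area of $Z$. So there is a configuration $q$ with mutual distances at least $20\rho$. Moreover, given two wide configurations $p$ and $p'$, we can take $q$ at distance at least $20\rho$ from both.

Move the points of $p$ to those of $q$ one at a time. The closed balls of radius $4\rho$ around the resting points are disjoint embedded discs, so the moving point can avoid them. By Lemma~\ref{puncture} this gives a path in $U$ from $Z_p$ to $Z_q$. The same holds for $p'$. Finally, $q$ remains wide under small deformations of $Z$, so $[Z]$ is locally constant.
\end{proof}

\begin{lemma}\label{roomy}
Let $T$ be a good gluing. Then the cone angles of $Z(T)$ exceed $2\pi$, and the underlying Riemann surface is roomy.
\end{lemma}

\begin{proof}
The unit circle around a vertex follows a cycle, so the cone angle is at least $10R/\sinh1>2\pi$. The open sectors of radius $R/4$ at a vertex form a disc. A closed curve shorter than $R/4$ lies either in such a disc or in $S(T)$, and in both cases it is contractible. By Fact~\ref{ahlfors} the hyperbolic systole is at least $R/4$.

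There are at most $15g$ corners, each of angle at most $\pi e^{-R/4}$. So the number $V$ of vertices is at most $8ge^{-R/4}$. By \eqref{euler} we have $0\leq k\leq V/2\leq ge^{-100\rho}$.
\end{proof}

We write $[T]$ for the component of $U$ associated to this Riemann surface.

\begin{prop}\label{realize}
If two good gluings $T$ and $T'$ are linked, then $[T]=[T']$.
\end{prop}

\begin{proof}
For a continuous change of lengths this follows from Lemma~\ref{class}. Suppose that $T'$ is obtained from $T$ by a switch or by a collapse. Let $P$ be obtained from $T$ by cutting the two edges in the first case, and by removing the rhombus in the second. Then $P$ has four free sides of the same length $l\geq R/2$. By \ref{close} and \ref{collapse}, all its cycles and passages have length at least $4R$.

Let $Q_t$, for $0<t<1$, be the family of all hyperbolic rhombi of side $l$; one diagonal tends to zero as $t\to0$, and the other as $t\to1$. Glue $Q_t$ to the four free sides, and call $Z_t$ the resulting closed cone surface.

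For a switch from $ab,cd$ to $ac,bd$ we attach the sides in the cyclic order $a,b,d,c$. Then the two ways of flattening the rhombus produce $T$ and $T'$. Here $Z_t$ is made of $4g$ triangles, so its genus is at most $g$ by \eqref{euler}; as in \ref{collapse}, it is at least the genus of $T$. For a collapse we attach the sides as in $T$. Then $Z(T)$ is one of the $Z_t$, and one flattening produces $T'$. In both cases $Z_t$ has genus $g-k$ with $0\leq k\leq ge^{-100\rho}$.

The unit circle, or circular arc, around a vertex of $Z(P)$ follows a cycle or a passage. So all cone angles of $Z_t$ exceed $2\pi$, and Fact~\ref{ahlfors} applies.

\begin{claim}
For every $t$ we have $\mu(Z_t)\geq2\rho$.
\end{claim}

It is enough to prove this for the cone metric. First, a closed curve shorter than $4R$ which avoids the open unit balls around the vertices is contractible. Indeed, if it stays in $S(P)$ it is too short to be essential. Otherwise each of its excursions into $S(P)$ is too short to give a passage, so the curve can be pushed into $Q_t$ minus its vertices.

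Hence it suffices to show that, for every vertex, the ball of radius $R/40$ around it lies in a disc or an annulus; note that $2\rho+1<R/40$. Let $\delta$ be the length of the shorter diagonal of $Q_t$, let $u,v$ be its ends, and let $x,y$ be the other two corners. This diagonal divides $Q_t$ into two isosceles triangles. In them, $x$ and $y$ have distance at least $l/2\geq R/4$ from the diagonal, while $u$ and $v$ have distance at least $\delta/2$ from the opposite sides. So the sectors of radius $R/40$ at a vertex form a disc, unless $\delta<R/20$ and the vertex is the image of $u$ or $v$.

In that case let $W$ be the union of the following pieces:
\begin{enumerate}
\item the rhombus $Q_t$ minus the closed sectors of radius $l-R/5$ at $x$ and $y$;
\item the open sectors of radius $R/5$ at those corners of $P$, and those among $x,y$, which are identified with $u$ or $v$ in $Z_t$.
\end{enumerate}
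The pieces have disjoint interiors, and $W$ is a regular neighbourhood of the diagonal. It is a disc if $u\neq v$ in $Z_t$, and an annulus if $u=v$. Consider the function on $W$ equal to $l$ minus the distance in $Q_t$ from $\{x,y\}$ on the first piece, and to the distance from the corner on the other pieces. It is $1$-Lipschitz along paths, is at most $\delta/2$ on the diagonal, and tends to $R/5$ at the frontier of $W$. So $W$ contains the balls of radius $R/40$ around $u$ and $v$. The claim is proved.

Next choose $2k$ points of $Z(P)$ at distance at least $20\rho$ from the vertices, from the free sides, and from one another. They can be chosen one by one, because $Z(P)$ has area at least $g$, whereas the excluded area is at most
$$
\bigl(15\pi ge^{-R/4}+8R+2k\pi\bigr)e^{20\rho}<g.
$$
Call $p$ this configuration. In each $Z_t$ its points have mutual distances at least $20\rho$. Essential loops based at them have length at least $20\rho$, since shorter loops lie in $S(P)$. By Fact~\ref{ahlfors} the same bounds hold in the hyperbolic metric. By the claim and Lemma~\ref{puncture}, the curves $(Z_t)_p$ form a path in $U$. In the case of a collapse this path lies in $[T]$, by definition.

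It remains to examine an end of the path at which the rhombus flattens to give a good gluing $T_0$; thus $\delta\to0$. Fix a small $\varepsilon>0$, and define $W$ as above with $\varepsilon$ in place of $R/5$. The complement of $W$ in $Z_t$ is obtained from $Z(T_0)$ by removing the $\varepsilon$-disc around one vertex (if $u\neq v$) or two vertices (if $u=v$), and inserting two thin sectors centred at $x$ and $y$. The angles of these sectors tend to zero. We absorb each of them in a fixed thin sector of the adjacent triangle, by rescaling the angular coordinate. This gives embeddings as in Fact~\ref{aug}(3).

Therefore $(Z_t)_p$ converges to $Z(T_0)_{p'}$, where $p'=p$ if $u\neq v$, and $p'$ consists of $p$ and two distinct vertices of $T_0$ if $u=v$. Distinct vertices have distance at least $R/2$, so $p'$ is wide by Fact~\ref{ahlfors}. Hence our path lies in $[T_0]$. Applying this to both ends for a switch, and to one end for a collapse, we get $[T]=[T']$.
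\end{proof}

\subsection{Connectedness properties of the systole function}
We first associate a gluing to a surface of large systole. With $C$ as in Lemma~\ref{M}, set $A:=2C+10$.

\begin{prop}\label{delaunay}
Let $X\in\Mg$ satisfy $\sys X\geq100AR$. Then $g\geq M^4$, and $X\in[T]$ for some sparse gluing $T$.
\end{prop}

\begin{proof}
Set $r=AR$. As $X$ contains an embedded disc of radius $50r$, comparing areas gives $g\geq M^4$.

Choose a maximal $r$-separated subset of $X$. The balls of radius $r/2$ around its points are embedded and disjoint, so it has at most $5ge^{-r/2}\leq g/M$ points. Take its Delaunay decomposition, and divide the cells into triangles by diagonals. Each triangle is inscribed in a circle of radius at most $r$, so its side lengths lie in $[r,2r]$. A chord of length $l$ subtending an angle $\phi$ in a circle of radius $r'$ satisfies $\sinh(l/2)=\sinh r'\sin(\phi/2)$. Hence in each triangle
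$$
\sinh(l_i/2)\leq\sinh(l_j/2)+\sinh(l_k/2).
$$
This gives $l_i\leq\max\{l_j,l_k\}+2$, and so $l_j+l_k-l_i\geq r-2$. By \eqref{angle} every vertex has valency at least $2e^{r/2-1}$.

For $1/A\leq t\leq1$ let $X_t$ be the cone surface made of hyperbolic triangles whose sides are $t$ times the original ones. After multiplying its metric by $1/t$, these become the comparison triangles, in curvature $-t^2$, of the triangles of $X$. Now a triangle of $X$ is a CAT$(-t^2)$ space. So its angles are at most those of the comparison triangle, and the cone angles of $X_t$ are at least $2\pi$. Moreover, Reshetnyak's majorization theorem \cite{Re} provides a $1$-Lipschitz map from the filled comparison triangle to the original one, which is isometric on each side. These maps define a $(1/t)$-Lipschitz homotopy equivalence $X_t\to X$. Thus essential curves of $X_t$ have length at least $t\sys X\geq100R$. By Fact~\ref{ahlfors} the underlying Riemann surfaces form a path in $U$.

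At $t=1/A$ we have a gluing $T$ satisfying all the conditions for being sparse, except possibly the one on the girth. Its cone angles are at least $2e^{r/2-1}e^{-2R}\geq100R$. Suppose that $S(T)$ contains an essential closed curve shorter than $100R$; we may take it to be simple. It is contractible in $Z(T)$, so it bounds a disc, which must contain a vertex $v$. Lift this disc to the universal cover of $Z(T)$, which is CAT$(0)$. The geodesic projection to the circle of directions at $v$ does not increase the length of curves outside the unit ball around $v$, and it has degree $\pm1$ on our curve. So the length of the curve is at least the cone angle at $v$, a contradiction.
\end{proof}

By Theorem~\ref{switch} and Propositions~\ref{realize} and \ref{delaunay}, all surfaces of $\Mg$ with systole at least $100AR$ lie in one component of $U$. To take markings into account we use the following theorem, which we state in dual form. A \emph{polygonal system} on a closed surface of genus $g$ is a set of $2g$ simple loops, meeting only at a common base point, which cut the surface into a polygon. If $\alpha$ and $\beta$ are consecutive sides of the polygon, a \emph{slide} replaces the loop $\beta$ by the diagonal $\alpha\beta$ cutting off these two sides.

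\begin{fact}[{\cite[Thm.~5.3]{Be}}]\label{slides}
Any two polygonal systems are related, up to isotopy, by a finite sequence of slides.
\end{fact}

In \cite{Be} this is proved for a surface with one boundary component containing the base point; capping the boundary gives our statement.

\begin{prop}\label{marked}
All the points of $\Tg$ with systole at least $100AR$ lie in one path component of $\{X\in\Tg:\ \mu(X)>\rho\}$.
\end{prop}

\begin{proof}
We may assume that such points exist. By Propositions~\ref{delaunay}, \ref{reduce} and \ref{onevertex} there is a standard gluing $T$ with one vertex and girth at least $20R$; its genus is $g$. Choose a marking of $Z(T)$. Let $\widetilde U$ be its component in the open set $\{\mu>\rho\}\subset\Tgh$, and let $G\subset\Mod$ be the stabilizer of $\widetilde U$.

The images in $\Mgb$ of the components of $\{\mu>\rho\}$ are open, and any two are equal or disjoint. So $\widetilde U$ maps onto $[T]$, and every point with systole at least $100AR$ has a $\Mod$-translate in $\widetilde U$. By Fact~\ref{aug}(1) the open set $\widetilde U\cap\Tg$ is connected, hence path connected. It therefore suffices to prove that $G=\Mod$.

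For a nonseparating simple closed curve $\alpha$, let $K_\alpha$ be the group of mapping classes which preserve $\alpha$ and its sides, and become trivial after cutting along $\alpha$ and capping with two discs. It contains the Dehn twist about $\alpha$, and the maps pushing either disc along a loop (see \cite[Ch.~4]{FM}). Let $\mathcal C$ be the set of the curves $\alpha$ such that $K_\alpha\subset G$. This set is $G$-invariant.

\begin{claim}
Every nonseparating edge $\alpha$ of $T$ belongs to $\mathcal C$.
\end{claim}

By \ref{collapse} the collapse of $\alpha$ is a good gluing $T_0$, of genus $g-1$. The proof of Proposition~\ref{realize}, with $k=0$, gives a path in $\widetilde U$ from $Z(T)$ to a point $Z'$ at which exactly $\alpha$ is pinched. Its normalization is $Z(T_0)$, with a wide pair of points.

The stratum of $Z'$ is $\mathcal T_{g-1,2}$. The fibre through $Z'$ of the forgetful map to $\mathcal T_{g-1}$ is preserved by $K_\alpha$, and it is the universal cover of the space of ordered pairs of distinct points of $Z(T_0)$. That space deformation retracts onto the set of pairs at hyperbolic distance at least $4\rho$: push the second point radially away from the first, which is possible as the systole is at least $10\rho$. The part of the fibre lying over this set is thus connected and $K_\alpha$-invariant, and it contains $Z'$. By Lemma~\ref{puncture} it lies in $\widetilde U$. Hence $K_\alpha\subset G$, as claimed.

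The $2g$ edges of $T$ outside a spanning tree of the dual graph form a polygonal system, whose loops lie in $\mathcal C$ by the claim. We show that this property is preserved by a slide replacing $\beta$ by $\alpha\beta$. It is enough to find an element of $K_\alpha$ taking $\beta$ to $\alpha\beta$. A regular neighbourhood of $\alpha\cup\beta$ is a one-holed torus or a pair of pants. In the first case the twist about $\alpha$, or its inverse, will do.

In the second case the boundary curves of the pair of pants are $\alpha$, $\beta$ and $\alpha\beta$. After cutting along $\alpha$ and capping, $\beta$ and $\alpha\beta$ bound an annulus containing exactly one of the two discs. The complement of this annulus is connected, since $\alpha$ and $\beta$ are independent in homology. Push the disc out of the annulus across $\alpha\beta$, then through the complement avoiding the other disc, and back to its place across $\beta$. This element of $K_\alpha$ takes $\beta$ to $\alpha\beta$.

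Every nonseparating curve belongs to some polygonal system. By Fact~\ref{slides}, all of them lie in $\mathcal C$. So $G$ contains all Dehn twists about nonseparating curves, and these generate $\Mod$ \cite[Ch.~4]{FM}.
\end{proof}

\begin{thm}\label{main}
There is a constant $c>0$ with the following property. For every $g\geq2$ and $L>0$, any two points of $\Tg$ with systole at least $L$ are joined by a path along which the systole is at least $cL$.

The same holds in $\Mg$.
\end{thm}

\begin{proof}
Set $R=L/(100A)$. There is an absolute constant $L_0$ such that, if $L\geq L_0$, then $R$ is large enough for all the preceding arguments. In this case, by Proposition~\ref{marked}, the two points are joined by a path in $\Tg$ along which $\mu>r$, where $r=\rho=L/(10^5A)$. If $L<L_0$, any path between them has this property for $r=\min\{L,\mu_0\}$.

Compose the path with the map $\Phi$ of Proposition~\ref{repair}. Its endpoints do not move, since $L\geq r/4$. Along the new path the systole is at least $r/4\geq cL$, where
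$$
c:=\frac14\min\Bigl\{\frac1{10^5A},\ \frac{\mu_0}{L_0}\Bigr\}.
$$
The statement for $\Mg$ follows by projection.
\end{proof}

\begin{cor}\label{cor}
There are constants $c,c'>0$ such that the following hold for all $g\geq2$.
\begin{enumerate}
\item Every $X\in\Mg$ is joined to every global maximum of the systole by a path along which the systole is at least $c\sys X$.
\item For every $\phi\in\Mod$ there is a path $X_t$ in $\Tg$ with $X_1=\phi X_0$ and $\sys X_t\geq c'\log g$ for all $t$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is Theorem~\ref{main} with $L=\sys X$. By \cite{BS} there is an absolute constant $c_0>0$ such that every $\Tg$ contains a point $X_0$ with $\sys X_0\geq c_0\log g$. For part (2), apply the theorem to $X_0$ and $\phi X_0$.
\end{proof}

\begin{remark}
The order of growth in Corollary~\ref{cor}(2) is optimal, since $\sys\leq2\log(4g-2)$ on $\Tg$. The constant $c$ given by our proof is very small, and we have not tried to improve it. We do not know whether $cL$ can be replaced by $L-o(L)$ in Theorem~\ref{main}.
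\end{remark}

\end{document}
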